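# Random walks on groups spend quadratic time in balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Lyons, Peres, Sun and Zheng that a transient random walk on a finitely generated group spends expected time $O(r^2)$ in a ball of radius $r$. The best general bound was $O(r^{5/2})$. We also prove their conjecture that a tree of the wired spanning forest has expected volume $O(r^4)$ in such a ball. Both follow from a proof of Hutchcroft's conjecture that superpolynomial growth makes the isoperimetric and spectral profiles roughly slowly varying. The results hold on all vertex-transitive graphs.

## 1. Introduction

Throughout, $\Gamma=(V,E)$ is an infinite, connected, simple, vertex-transitive graph of finite degree $D$, with base point $o$, metric $d$ and balls $B(x,r)$. Let $P$ be the transition matrix of simple random walk and $\partial A$ the edge boundary of $A\subset V$. Unmarked norms are $\ell^2$ norms. Put
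$$\mathcal E(f)=\langle (I-P)f,f\rangle=\frac1D\sum_{\{x,y\}\in E}(f(x)-f(y))^2 .$$
For real $v\ge1$, the *isoperimetric* and *spectral profiles* are
$$\Phi(v)=\min_{0<|A|\le v}\frac{|\partial A|}{D|A|},\qquad \Lambda(v)=\min\{\mathcal E(f):\|f\|=1,\ |\operatorname{supp}f|\le v\}.$$
Both are positive and nonincreasing, and they tend to $0$ exactly when $\Gamma$ is amenable. A minimiser for $\Lambda$ can be taken nonnegative.

Call a Markov chain $(X_n)$ on $V$ *admissible* if its transition matrix $Q$ is doubly stochastic, $Q$ is invariant under a transitive group of automorphisms, and the pairs $\{x,y\}$ with $Q(x,y)>0$ form a connected graph on $V$. Simple random walk is admissible. So is every random walk on a finitely generated group whose step distribution has generating support, with no symmetry or moment assumption. Walks start at $o$ unless stated otherwise. Set
$$L_r=|\{n\ge 0:X_n\in B(o,r)\}|,\qquad \sigma(n,r)=\sup_{z\in V}\mathbb P(X_n\in B(z,r)).$$
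Let $\mathcal T_o$ be the component of $o$ in the wired uniform spanning forest of $\Gamma$.

### Previous results

Lyons, Peres, Sun and Zheng [LPSZ] conjectured that on Cayley graphs $\mathbb E L_r=O(r^2)$ for transient symmetric walks, and that $\mathbb E|\mathcal T_o\cap B(o,r)|=O(r^4)$. See also [Z]. The first conjecture requires the support of the walk to generate the group [H]. The following was known.

- Both conjectures hold for groups of polynomial growth and for nonamenable groups. For general groups and finite-range symmetric walks, [LPSZ] proves the bounds
$$O\big(r^2\log^{1/2}|B(o,r)|\big)=O(r^{5/2}),\qquad O\big(r^4\log^{3/2}|B(o,r)|\big)=O(r^{11/2}).$$
- Lee, Peres and Smart [LPS], refining [LP], proved $\mathbb P(d(o,X_n)\le r)=O(r/\sqrt n)$ for simple random walk.
- Peres and Zheng obtained every power of $r/\sqrt n$ for groups without Shalom's property $H_{\rm FD}$ (unpublished; see [Z, H]).
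- Hutchcroft [H] obtained every power, and hence both conjectures, assuming that $\Phi$ or $\Lambda$ is *roughly slowly varying*, that is, comparable to a slowly varying function. He conjectured that both profiles have this property on every transitive graph of superpolynomial growth. He noted that he could not prove even $\Phi(2v)\ge c\,\Phi(v)$ in general.

### New results

**Theorem A.** *On every transitive graph $\Gamma$, the following hold for all $r\ge1$.*

1. *For every transient admissible walk, $\mathbb E L_r\le Cr^2$. Moreover $\mathbb P(L_r>tr^2)\le 2e^{-ct}$ for $t>0$.*
2. *$\mathbb E|\mathcal T_o\cap B(o,r)|\le Cr^4$.*

*The constants $c,C>0$ depend only on the graph and the walk.*

Both exponents are attained on $\mathbb Z^5$.

**Theorem B.** *Suppose $\Gamma$ has superpolynomial growth. Let $Q$ be admissible, and suppose that $Q$ is symmetric or that $Q(o,o)>0$.*

1. *For every $p\ge1$ there is $C_p$ such that $\sigma(n,r)\le C_p(r/\sqrt n)^p$ for all $n,r\ge1$.*
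2. *There are $c>0$ and a function $\omega(n)\to\infty$ such that, for all $n,r\geq 1$,*
$$\sigma(n,r)\le 3\exp\big(-c\min\{n/r^2,\ \omega(n)\}\big).$$

*For simple random walk on an amenable graph, one can take $c=1/(48D)$, with $C_p$ and $\omega$ depending on $\Gamma$ only through $D$.*

In particular, on every finitely generated group that is not virtually nilpotent, simple random walk satisfies
$$\limsup_{n\to\infty}\mathbb P\big(d(o,X_n)\le\varepsilon\sqrt n\big)\le 3e^{-c/\varepsilon^2}.$$
The order $\varepsilon^{-2}$ is attained on $(\mathbb Z/2)\wr\mathbb Z$, by confining the base walk to an interval [H].

**Theorem C.** *Suppose $\Gamma$ has superpolynomial growth, and let $\Psi$ be $\Phi$ or $\Lambda$. Then*
$$\limsup_{v\to\infty}\frac{\Psi(v)}{\Psi(Mv)}\le2\qquad\text{for every }M\ge1,\tag{1}$$
*and $\Psi$ is roughly slowly varying. More precisely, for $M\ge 1$ and $\eta>0$ there is $\delta=\delta(D,M,\eta)\in(0,1]$ such that, if $\Gamma$ is also amenable,*
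$$\Psi(Mv)\ge\min\Big\{\delta,\ \frac{\Psi(v)}{2+\eta}\Big\}\qquad\text{for all }v\ge1.\tag{2}$$

This proves Hutchcroft's conjecture as stated. He also suggests the stronger statement with $1$ in place of $2$ in (1), which we do not prove. Our function $\omega$ is not explicit. Under additional growth and regularity assumptions, [H] gives an explicit one.

### Method

We start from an idea of Tessera [Te, §4.1]: a function $f$ that is nearly extremal for an isoperimetric profile gives a cocycle, $f$ minus its translate, adapted to one scale. The cocycle has small Lipschitz constant because $f$ has small gradient. It is large wherever the translate has separated from $f$.

Tessera forces separation by bounding the diameter of the support. We minimise the volume of the support instead, and let the random walk produce the separation. Related constructions appear in [LP] and [H].

As in [H], this requires regularity of the profile. The main new step obtains that regularity from the tensor square of the same construction. Multiplying $f$ by one of its translates at most doubles the Dirichlet energy on average. Either this shrinks the support by a large factor, or the support correlates with an approximate group. We show that the second case forces polynomial growth.

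Intersecting extremal sets with their translates is familiar from Hamidoune's isoperimetric method. Blachar [Bl] combines Balog–Szemerédi–Gowers arguments with approximate groups to study a different quantity, the entropy of random walks.

## 2. Conventions and cited theorems

In §§2–4, $\Gamma$ is amenable and $G$ is a closed transitive subgroup of $\operatorname{Aut}\Gamma$. The group $G$ is totally disconnected and locally compact, and it is unimodular by [SW]. Normalise its Haar measure $m$ so that
$$m\{g:gx=y\}=1\qquad(x,y\in V).$$
Thus $\int_G h(gx)\,dg=\sum_y h(y)$ for every $x$ and every nonnegative or summable $h$.

The set $S=\{g:d(o,go)\le1\}$ is compact, open and symmetric. For $n\ge1$ we have $S^n=\{g:d(o,go)\le n\}$, so $m(S^n)=|B(o,n)|$. For a Cayley graph, one may take $G$ to be the group itself with counting measure.

A *$K$-approximate subgroup* is an open, precompact, symmetric set $H\ni1$ such that $H^2$ is covered by $K$ left translates of $H$. We use two results about these sets.

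**Theorem I** (Balog–Szemerédi–Gowers; Tao [Ta, §5]). *For every $\varepsilon>0$ there is an integer $K$ with the following property. Let $\Omega$ be a nonempty open precompact subset of a unimodular locally compact group, with*
$$\int(1_\Omega*1_{\Omega^{-1}})^2\,dm\ge\varepsilon\, m(\Omega)^3.$$
*Then $m(\Omega\cap xH)\ge m(\Omega)/K$ for some $K$-approximate subgroup $H$ and some $x$.*

**Theorem II.** *For every $K$ there is an integer $n_0(K)\geq 1$ with the following property. Let a totally disconnected locally compact group be generated by a compact symmetric set $T\ni1$. If $T^{n_0(K)}$ lies in a $K$-approximate subgroup, then the group has polynomial growth.*

For discrete groups, Theorem II is due to Breuillard, Green and Tao [BGT, Corollary 11.2]. This case suffices for all our results on finitely generated groups. The totally disconnected case is in Cavallucci [Cav] and rests on Carolino's structure theorem [Car].

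## 3. The embedding attached to a function

Let $f\ge0$ be finitely supported, with $\|f\|=1$. Define $F:V\to L^2(G)$ and a kernel $k$ by
$$F(x)(g)=f(gx),\qquad k(x,y)=\langle F(x),F(y)\rangle .$$
The $F(x)$ are nonnegative unit vectors, so $0\le k\le 1$. For every $x$,
$$\sum_yP(x,y)\big(1-k(x,y)\big)=1-\int f(gx)\,(Pf)(gx)\,dg=\mathcal E(f).\tag{3}$$

**Lemma 1.** *Let $Q$ be admissible and $G$-invariant. If $\mathcal E(f)\le 1/(2Dr^2)$, then $\sigma(n,r)\le2\|Q^nf\|$.*

*Proof.* By (3), $1-k(x,y)\le D\mathcal E(f)$ for adjacent $x,y$. The function $\sqrt{1-k(x,y)}=\|F(x)-F(y)\|/\sqrt2$ is a pseudometric, so for all $x,y$,
$$1-k(x,y)\le D\,\mathcal E(f)\,d(x,y)^2.$$
Hence $k(z,\cdot)\ge\frac12$ on $B(z,r)$. Since $k\ge0$,
$$\tfrac12\,\mathbb P(X_n\in B(z,r))\le\sum_yQ^n(o,y)k(z,y)=\int f(gz)\,(Q^nf)(go)\,dg\le\|Q^nf\|.\qquad\square$$

**Lemma 2.** *The functions $f_g(x)=f(x)f(gx)$ satisfy*
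$$\int\|f_g\|^2\,dg=1,\qquad\int\mathcal E(f_g)\,dg\le2\,\mathcal E(f).$$

*Proof.* The first identity follows from the normalisation of $m$. For the second,
$$\begin{aligned}\int\mathcal E(f_g)\,dg&=1-\sum_{x,y}P(x,y)f(x)f(y)k(x,y)\\&=\mathcal E(f)+\sum_{x,y}P(x,y)f(x)f(y)\big(1-k(x,y)\big).\end{aligned}$$
Use $f(x)f(y)\le\frac12(f(x)^2+f(y)^2)$, the symmetry of $P$ and $k$, and (3). The last sum is then at most $\mathcal E(f)$. $\square$

For a finite set $A\subset V$, define
$$\mathcal I(A)=\int_G|A\cap gA|^2\,dg .$$
Since $\int|A\cap gA|\,dg=|A|^2$, we have $\mathcal I(A)\le|A|^3$.

**Lemma 3.** *If $A=\operatorname{supp}f$ and $u\ge\frac12$, then*
$$\Lambda(2u)\Big(1-2\sqrt{\mathcal I(A)/u^3}\Big)\le2\,\mathcal E(f).$$

*Proof.* We first show that if $h\ge0$ is finitely supported and $|U|\le u$, then
$$\mathcal E(h)\ge\Lambda(2u)\big(\|h\|^2-2\|h\|\,\|h1_{U^c}\|\big).\tag{4}$$
Put $a=\|h1_U\|$, $b=\|h1_{U^c}\|$ and $t=b/\sqrt u$. If $a<b$, the right side of (4) is negative, so assume $a\ge b$.

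At most $u$ points outside $U$ satisfy $h>t$. Thus $(h-t)_+$ is supported on at most $2u$ points. Its norm is at least $a-t\sqrt u=a-b$, and its Dirichlet energy is at most $\mathcal E(h)$. Since $(a-b)^2\ge\|h\|^2-2\|h\|b$, we get (4).

Now let $\mathcal B=\{g:|A\cap gA|>u\}$, so that $m(\mathcal B)\le \mathcal I(A)/u^2$. Choose sets $U_g$ of size at most $u$ as follows.

- For $g\notin\mathcal B$, let $U_g=\operatorname{supp}f_g=A\cap g^{-1}A$.
- For $g\in\mathcal B$, let $U_g=\{x:f(x)^2>1/u\}$. Then $\|f_g1_{U_g^c}\|^2\le u^{-1}\sum_xf(gx)^2=1/u$.

It follows that $\int\|f_g1_{U_g^c}\|^2dg\le \mathcal I(A)/u^3$. Apply (4) to $f_g$ and $U_g$, and integrate over $g$. Cauchy–Schwarz and Lemma 2 give the result. $\square$

## 4. Overlaps of Følner sets

Given a symmetric set $H\ni 1$, call a subset of $G$ *$H$-separated* if $st^{-1}\notin H$ for all distinct $s,t$ in it.

**Lemma 4.** *For all integers $K,J\ge1$ there is $N=N(K,J)$ with the following property. If $H$ is a $K$-approximate subgroup of $G$ and every $H$-separated subset of $S^N$ has at most $J$ elements, then $\Gamma$ has polynomial growth.*

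*Proof.* Put $n_0=n_0(K^{4J})$, $N=4Jn_0$ and $T=H\cap S^{2J}$. The set $T$ is an open symmetric neighbourhood of $1$. It generates an open, hence closed, subgroup $G_1$, for which $\overline T\subset T^2$ is a compact symmetric generating set.

*Step 1: it suffices to show that $G_1$ has polynomial growth.* Choose nested sets $\{1\}=Z_0\subset Z_1\subset\dots\subset Z_J$, where $Z_i$ is a maximal $H$-separated subset of $S^i$. Their sizes lie in $[1,J]$, so $Z_i=Z_{i+1}=:Z$ for some $i<J$.

By maximality, $ZS\subset S^{i+1}\subset HZ$. If $zs=hz'$ with $z,z'\in Z$ and $s\in S$, then $h\in S^{2i+1}$. Hence $ZS\subset TZ$. By induction $S^n\subset ZS^n\subset T^nZ$, and so
$$|B(o,n)|\le J\,m(T^n).$$

*Step 2: $T^{2n_0}\subset H^{2J}$.* Form a graph on the set $T^{2n_0}\subset S^N$ by joining distinct $s,t$ when $st^{-1}\in H$. This graph is connected, because $1\in T\subset H$. It has no geodesic of length $2J$, since alternate vertices of such a geodesic would form an $H$-separated set of size $J+1$. So every vertex is within $2J$ steps of $1$, as required.

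*Step 3: apply Theorem II.* Let $H_1=H^{2J}\cap G_1$. The set $H_1^2\subset H^{4J}\cap G_1$ is covered by $K^{4J-1}$ left translates of $H$. If a translate $xH$ contains a point $y\in G_1$, then
$$xH\cap G_1\subset y(H^2\cap G_1)\subset yH_1.$$
Thus $H_1$ is a $K^{4J}$-approximate subgroup of $G_1$. It contains $\overline T^{\,n_0}$ by Step 2. By Theorem II, $G_1$ has polynomial growth. $\square$

**Proposition 5.** *For every $\varepsilon>0$ there is $\delta_0>0$, depending only on $\varepsilon$, with the following property. If $\Gamma$ has superpolynomial growth, $|A|\le w$ and $|\partial A|\le\delta_0w$, then $\mathcal I(A)\le\varepsilon w^3$.*

*Proof.* Take $K$ from Theorem I and $N=N(K^2,2K)$ from Lemma 4. Put $\delta_0=\varepsilon^{1/3}/(4NK)$.

Suppose that $\mathcal I(A)>\varepsilon w^3$, and write $a=|A|$. Since $\mathcal I(A)\le a^3$, we have $a\ge\varepsilon^{1/3}w$. Therefore $|\partial A|\le a/(4NK)$.

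The compact open set $\Omega=\{g:go\in A\}$ has measure $a$, and
$$(1_\Omega*1_{\Omega^{-1}})(g)=m(\Omega\cap g\Omega)=|A\cap gA|.$$
As $\mathcal I(A)\ge\varepsilon a^3$, Theorem I gives a $K$-approximate subgroup $H_0$ and a set $Y=\Omega\cap xH_0$ with $m(Y)\ge a/K$.

For $s\in S$, the vertex $so$ equals $o$ or is adjacent to it. Hence
$$m(\Omega s^{-1}\triangle\Omega)\le\sum_{y\sim o}\int|1_A(gy)-1_A(go)|\,dg=2|\partial A|.$$
By right invariance of $m$ and the triangle inequality, every $s\in S^N$ satisfies $m(\Omega s\triangle\Omega)\le 2N|\partial A|\le a/(2K)$. Since $Ys\subset\Omega s$, this gives
$$m(Ys\cap\Omega)\ge \frac a{2K}\qquad(s\in S^N).$$

So among any $2K+1$ elements of $S^N$ there are two, $s$ and $t$, with $Ys\cap Yt\ne\emptyset$. For these, $st^{-1}\in Y^{-1}Y\subset H_0^2$. The set $H_0^2$ is a $K^2$-approximate subgroup, so Lemma 4 shows that $\Gamma$ has polynomial growth. This is a contradiction. $\square$

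## 5. Proof of Theorem C

If $\Gamma$ is nonamenable, both profiles have positive limits, so they are slowly varying and (1) holds. Assume that $\Gamma$ is amenable. Fix $M$ and $\eta$, and let $\varepsilon>0$ be small in terms of them. Take $\delta_0$ from Proposition 5 and put $w=Mv$. To prove (2), we may assume $\Psi(w)<\delta$, where $\delta$ is as small as we wish in terms of $D,M,\eta$.

**The spectral profile.** Let $f\ge0$ attain $\lambda=\Lambda(w)$, and put $\theta=\lambda^{1/4}<1$. At most $Dw$ edges meet the support of $f$. By the coarea formula and Cauchy–Schwarz,
$$\int_0^\infty|\partial\{f>t\}|\,dt=\sum_{\{x,y\}\in E}|f(x)-f(y)|\le D\sqrt{w\lambda}.$$
So for some $t\in(0,\theta/\sqrt w\,]$, the set $A=\{f>t\}$ satisfies $|\partial A|\le D\theta w$. If $\delta$ is small, then $D\theta\le\delta_0$, and Proposition 5 gives $\mathcal I(A)\le\varepsilon w^3$.

The function $h=(f-t)_+$ has support $A$, norm at least $1-t\sqrt w\ge1-\theta$, and Dirichlet energy at most $\lambda$. Lemma 3, applied to $h/\|h\|$ with $u=v/2$, gives
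$$\Lambda(v)\Big(1-2\sqrt{8M^3\varepsilon}\Big)\le\frac{2\,\Lambda(w)}{(1-\theta)^2}.$$
For $\varepsilon$ and $\delta$ small enough, this yields $\Lambda(v)\le(2+\eta)\Lambda(w)$.

**The isoperimetric profile.** Let $A$ attain $\Phi(w)$, and put $a=|A|\le Mv$. If $D\delta\le\delta_0$, then $|\partial A|\le\delta_0a$, so Proposition 5 gives $\mathcal I(A)\le\varepsilon a^3$.

An edge leaving $A\cap gA$ either leaves $A$ from a vertex of $gA$, or leaves $gA$ from a vertex of $A$. The number of edges of each kind has integral $a|\partial A|$ over $g$. Therefore
$$\begin{aligned}2a^2\Phi(w)&\ge\frac1D\int|\partial(A\cap gA)|\,dg\ \ge\ \Phi(v)\int_{|A\cap gA|\le v}|A\cap gA|\,dg\\&\ge\Phi(v)\Big(a^2-\frac{\mathcal I(A)}v\Big)\ \ge\ (1-M\varepsilon)\,a^2\,\Phi(v).\end{aligned}$$
For $\varepsilon$ small enough, this yields $\Phi(v)\le(2+\eta)\Phi(w)$. This proves (2). Since $\Psi(v)\to0$, (1) follows.

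**Rough slow variation.** By (1), we can choose $v_1<v_2<\cdots$ with $v_{j+1}/v_j\to\infty$ so slowly that $\Psi(v_j)\le3\Psi(v_{j+1})$ for every $j$. Define $\widetilde\Psi(v_j)=\Psi(v_j)$, and interpolate $\log\widetilde\Psi$ linearly as a function of $\log v$. The slopes tend to zero, so $\widetilde\Psi$ is slowly varying. By monotonicity, $\widetilde\Psi/3\le\Psi\le3\widetilde\Psi$ on $[v_1,\infty)$. $\square$

## 6. Proof of Theorem B

### Standard reductions

In this subsection $\Gamma$ may have any growth. Let $R=Q$ if $Q(o,o)>0$, and let $R=(I+Q)/2$ otherwise. Then $R$ is admissible, and
$$\|Q^nf\|^2\le2\|R^nf\|^2\qquad\text{for all }f\ge0\text{ in }\ell^2(V).\tag{5}$$
Only the second case needs proof, and there $Q$ is symmetric. Expand
$$\|R^nf\|^2=4^{-n}\sum_{j=0}^{2n}\binom{2n}{j}\langle Q^jf,f\rangle.$$
The odd terms are nonnegative. For even $j$ we have $\langle Q^jf,f\rangle=\|Q^{j/2}f\|^2\ge\|Q^nf\|^2$, and these terms have total weight at least $\frac12$. This proves (5).

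Next, there is $\kappa>0$ such that
$$\|h\|^2-\|Rh\|^2\ge\kappa\,\mathcal E(h)\qquad(h\in\ell^2(V)).\tag{6}$$
Indeed, since $R$ is doubly stochastic, the left side equals
$$\frac12\sum_{x,y,z}R(x,y)R(x,z)(h(y)-h(z))^2\ \ge\ R(o,o)\sum_{x,y}R(x,y)(h(x)-h(y))^2.$$
By admissibility, the ends of each edge of $\Gamma$ are joined by a chain of bounded length and diameter, along whose steps $R(x,y)+R(y,x)$ is bounded below. Each pair $\{x,y\}$ lies on boundedly many of these chains. Cauchy–Schwarz now gives (6). For simple random walk, the display gives $\kappa=\frac12$.

We now use the Faber–Krahn method of Grigor'yan and Coulhon (see [Co]). Let $f\ge0$ have norm $1$ and support of size at most $v$. Put $h=R^nf$ and $y_n=\|h\|^2$. Then $\|h\|_1=\|f\|_1\le\sqrt v$.

For $t=y_n/(4\sqrt v)$, the function $(h-t)_+$ is supported on at most $4v/y_n$ points. Its squared norm is at least $y_n-2t\|h\|_1\ge y_n/2$. So $\mathcal E(h)\ge\Lambda(4v/y_n)\,y_n/2$, and (6) gives
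$$y_{n+1}\le y_n\Big(1-\frac\kappa2\,\Lambda(4v/y_n)\Big).\tag{7}$$
Let $b\ge1$. If $y_n>1/b$, then $y_j>1/b$ for all $j\le n$. Iterating (7) therefore gives
$$y_n\le\max\big\{1/b,\ \exp(-\kappa n\Lambda(4bv)/2)\big\}.\tag{8}$$

### The amenable case

Let $G$ be the closure of a transitive group of automorphisms preserving $Q$. It also preserves $Q$.

Given $r\ge1$, put $\lambda=1/(2Dr^2)$. Let $v$ be the **smallest** integer with $\Lambda(v)\le\lambda$. Since $\Lambda(1)=1$, we have $v\ge2$ and
$$\Lambda(v/2)>\lambda.\tag{9}$$
Let $f\ge0$ attain $\Lambda(v)$. Lemma 1, (5) and (8) give, for every $b\ge1$,
$$\sigma(n,r)\le3\max\big\{b^{-1/2},\ \exp(-\kappa n\Lambda(4bv)/4)\big\}.\tag{10}$$
Write $\delta(M)=\delta(D,M,1)$ for the constant in (2).

*Part 1.* Take $M=3^{2p}$. By (2), (9) and induction,
$$\Lambda(M^jv/2)\ge3^{-j}\delta(M)\lambda\qquad(j\ge0).$$
Choosing $j=\lceil\log_M(8b)\rceil$ gives
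$$\Lambda(4bv)\ge\tfrac13(8b)^{-1/(2p)}\,\delta(M)\,\lambda .$$
We may assume $\tau=n/r^2\ge1$. With $b=\tau^p$, (10) gives
$$\sigma(n,r)\le3\max\{\tau^{-p/2},\,e^{-c_p\sqrt\tau}\}\le C_p\,\tau^{-p/2}.$$

*Part 2.* Put $c=\kappa/(24D)$. Fix an integer $T\ge1$ and take $b=e^{2cT}$. Choose $r_T\ge1$ so that $\lambda/3\le\delta(8b)$ whenever $r\ge r_T$. For such $r$, (2) and (9) give $\Lambda(4bv)\ge\lambda/3$. Then (10) gives
$$\sigma(n,r)\le3\exp\big(-c\min\{n/r^2,T\}\big).$$
If $n\ge Tr_T^2$, the same bound holds for $r<r_T$, because $\sigma(n,r)\le\sigma(n,r_T)\le3e^{-cT}$.

Let $\omega(n)$ be the largest $T$ with $Tr_T^2\le n$, or $0$ if there is none. Then $\omega(n)\to\infty$, and Part 2 follows. All constants depend only on $D$, $\kappa$ and, in Part 1, $p$.

### The nonamenable case

Here $\inf\Lambda>0$, so (6) gives $\|R\|\le e^{-\gamma}$ for some $\gamma>0$. Applying (5) to the indicator of a ball,
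$$\sigma(n,r)\le\sqrt2\,e^{-\gamma n}(D+1)^{r/2}.$$
For a suitable $C$, this is at most $3e^{-\gamma n/2}$ when $n\ge Cr^2$. When $n<Cr^2$, use $\sigma\le 1$. Together these give $\sigma(n,r)\le3e^{-cn/r^2}$ with $c=\min\{\gamma/2,1/C\}$, which implies both parts. $\square$

## 7. Proof of Theorem A

We first recall the classical estimate for polynomial growth. In that case $|B(o,r)|\asymp r^q$ for an integer $q\geq 1$, by Trofimov's theorem [Tr] and the Bass–Guivarc'h formula. The Coulhon–Saloff-Coste inequality [CS, LMS] gives $\Phi(v)\ge cv^{-1/q}$, and Cheeger's inequality gives $\Lambda(v)\ge c'v^{-2/q}$.

For $Q$ as in Theorem B, (5) and (7) then give $\|Q^n1_{\{x\}}\|^2\le Cn^{-q/2}$. The same holds for the transpose of $Q$. By Cauchy–Schwarz, $Q^n(x,y)\le Cn^{-q/2}$, and therefore
$$\sigma(n,r)\le C(r/\sqrt n)^q.\tag{11}$$
If $\Gamma$ has superpolynomial growth, Theorem B gives (11) with $q=5$.

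**Part 1.** Replacing $Q$ by $(I+Q)/2$ doubles every expected occupation time. So to bound expectations we may assume $Q(o,o)>0$.

If the growth is at most quadratic, transience bounds the expected number of visits to any vertex by $\sum_nQ^n(o,o)<\infty$. Summing over the ball gives $\mathbb E_xL_r\le Cr^2$ for every starting point $x$.

Otherwise (11) holds with some $q\ge3$. By transitivity,
$$\sup_x\mathbb E_xL_r\le1+\sum_{n\ge1}\min\{1,\ C(r^2/n)^{q/2}\}\le C'r^2.$$

For the tail bound, return to the original walk. By Markov's inequality there is an integer $\ell\le C''r^2$ with $\sup_x\mathbb P_x(L_r>\ell)\le\frac12$. Apply the strong Markov property at the $(j\ell+1)$-th visit to the ball. This gives
$$\mathbb P(L_r>(j+1)\ell)\le\tfrac12\,\mathbb P(L_r>j\ell),$$
and hence $\mathbb P(L_r>j\ell)\le2^{-j}$.

**Part 2.** If the growth is at most quartic, use $|\mathcal T_o\cap B(o,r)|\le|B(o,r)|$. Otherwise simple random walk is transient and (11) holds with some $q\ge5$.

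We argue as in [LPSZ, §3]. By Wilson's algorithm rooted at infinity [BLPS], $\mathbb P(x\in\mathcal T_o)$ is at most the probability that independent walks from $o$ and $x$ have intersecting paths. Hence
$$\mathbb P(x\in\mathcal T_o)\le\sum_{i,j\ge0}\sum_yP^i(o,y)P^j(x,y)=\sum_{n\ge0}(n+1)P^n(o,x).$$
Summing over $x\in B(o,r)$ gives
$$\mathbb E|\mathcal T_o\cap B(o,r)|\le1+\sum_{n\ge1}(n+1)\min\{1,\ C(r^2/n)^{q/2}\}\le C'r^4.\qquad\square$$
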